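\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Search bounds for quadratic equations]{Search bounds for quadratic equations in three and four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth quadratic equation of height $H$ in four variables, if soluble in integers, has a solution of size $O(H^{5.08})$, and that no exponent below $4$ is admissible. In three variables the corresponding exponents are $6.67$ and $3$. The upper bounds known before were $O(H^{84})$ and $O(H^{2100})$.
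\end{abstract}

\keywords{Quadratic equations; search bounds; Gauss sums; theta functions; Poincar\'e series}
\subjclass[2020]{Primary: 11D09; 11E20; 11F27; 11F72}

\maketitle

\section{Introduction}

In this paper we estimate the least integer solution of the equation
\begin{equation}\label{eq:F}
F(x)=Q(x)+b^{T}x+c=0,\qquad Q(x)=\tfrac12x^{T}Ax,
\end{equation}
in $n=3$ or $n=4$ variables. The polynomial $F$ has integer coefficients, and its height $H$ is the largest of their absolute values. The matrix $A$ is symmetric, and we assume that $D:=|\det A|\neq0$. Completing the square gives
\begin{equation*}
F(x)=Q(x+\xi)-N,\qquad \xi:=A^{-1}b,\qquad N:=Q(\xi)-c.
\end{equation*}
We call $F$ \emph{smooth} if $N\neq 0$, that is, if the quadric \eqref{eq:F} is not a cone. A \emph{search bound} is a function of $H$ which bounds the Euclidean norm $|x|$ of some integer solution whenever there is one.

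The first effective search bound for \eqref{eq:F} is due to Siegel \cite{Si}. Kornhauser showed that there is no polynomial bound for $n=2$ \cite{K1} and that there is one for $n\geq5$ \cite{K2}. Dietmann \cite{D} obtained polynomial bounds for all $n\geq3$. In three and four variables they are
\begin{equation}\label{eq:Dietmann}
O(H^{2100})\qquad\text{and}\qquad O(H^{84}),
\end{equation}
and to our knowledge they have not been improved. The surveys \cite{Fu}, \cite{M2} give further references. In the other direction, Kneser's example \cite{C1}, with one variable put equal to $1$, shows that the exponent must be at least $n/2$. By contrast, the exact exponents are known for homogeneous equations (Cassels \cite{C1}) and for rational solutions (Masser \cite{M1}).

Dietmann's treatment of four variables rests on the circle method; see also \cite{BD}. We view a weighted count of solutions as a Fourier coefficient of the vector-valued Siegel theta function, which we split into a harmonic part and a square-integrable part. The first is evaluated by means of Gauss sums. For the second we need only its norm, in the spirit of the work of Schulze-Pillot \cite{SP} and Rouse \cite{R} on definite forms. If $\det A<0$ the theta function has weight one, and there are no exceptional eigenvalues. If $\det A>0$ we weaken their effect by using the wave equation, as Friedman and Tillich \cite{FT} did to bound distances in a manifold. The local densities are controlled by a variant of Watson's transformations \cite{W}. In three variables we move a given solution by the units of a quaternion order. The use of a spectral gap to find small elements of arithmetic groups follows Li and Margulis \cite{LM}; see also \cite{CL}, \cite{St}.

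Let $\theta=7/64$ be the exponent of Kim and Sarnak \cite{KS} towards Selberg's eigenvalue conjecture, and put
\begin{equation}\label{eq:kappa}
\kappa:=\frac{1}{\sqrt{1-4\theta^2}}=\frac{32}{\sqrt{975}}=1.0248\ldots.
\end{equation}
Throughout, $\eps>0$ is arbitrarily small and may change from line to line. Implied constants depend at most on $\eps$. The words isotropic and anisotropic refer to the field $\Q$ unless another field is named.

\begin{thm}\label{thm:main1}
Let $n=4$. If $F$ is smooth and has an integer zero, then it has an integer zero $x$ with
\begin{equation*}
|x|\ll\begin{cases}
H^{5+\eps}&\text{if }\det A<0,\\
H^{2+3\kappa+\eps}&\text{if }\det A>0,
\end{cases}
\end{equation*}
where $2+3\kappa=5.0744\ldots$. If $Q$ is anisotropic, there is also an integer zero with $|x|\ll H^{4+\eps}D^{\kappa-1/2}$.
\end{thm}

\begin{thm}\label{thm:main2}
Let $n=3$. If $F$ is smooth and has an integer zero, then it has an integer zero $x$ with
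\begin{equation*}
|x|\ll H^{13\kappa/2+\eps},
\end{equation*}
where $13\kappa/2=6.6613\ldots$. If $Q$ is anisotropic, there is an integer zero with $|x|\ll H^{3}D^{2\kappa-1+\eps}\ll H^{6\kappa+\eps}$.
\end{thm}

Kneser's exponent $n/2$ turns out to be far from the truth in these dimensions.

\begin{thm}\label{thm:main3}
Let $n\in\{3,4\}$. There are smooth polynomials $F$ of arbitrarily large height $H$ which have integer zeros, all of them satisfying
\begin{equation*}
|x|\gg H^{n}.
\end{equation*}
One can take $Q$ anisotropic with $D$ bounded, and either definite or indefinite.
\end{thm}

\begin{remark}
The optimal exponent for smooth equations therefore lies in $[4,5.08]$ when $n=4$ and in $[3,6.67]$ when $n=3$. For anisotropic $Q$ of bounded determinant it equals $n$. We do not determine it in general. Nor do we treat cones, which are covered by \eqref{eq:Dietmann}. Under Selberg's conjecture the upper bounds hold with $\kappa=1$.
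\end{remark}

Section \ref{sec:prelim} contains the facts that we need about lattices, Gauss sums and automorphic functions. In Section \ref{sec:reduction} we replace a quaternary equation by one with large local densities. The two parts of the theta function are studied in Sections \ref{sec:L2} and \ref{sec:harmonic}, and are compared in Section \ref{sec:wave}. Section \ref{sec:ternary} deals with automorphs of ternary equations. The three theorems are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

From now on $F$ is smooth.

\subsection{Frames and lattices}
We have
\begin{equation}\label{eq:DN}
2(\det A)N=b^{T}\adj(A)\,b-2c\det A .
\end{equation}
Thus $2D|N|$ is a positive integer, and
\begin{equation}\label{eq:sizes}
D\ll H^n,\qquad |N|\ll H^{n+1}/D,\qquad |\xi|\ll H^n/D.
\end{equation}

Let $J$ be a diagonal matrix with entries $\pm1$ and the same signature as $A$. A \emph{frame} for $F$ is a real matrix $g$ with $A=g^{T}Jg$. Diagonalizing $A$ by an orthogonal matrix, we obtain a frame $g_0$ whose singular values are $O(H^{1/2})$ and have product $D^{1/2}$. Hence
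\begin{equation}\label{eq:g0}
|g_0x|\ll H^{1/2}|x|,\qquad |x|\ll (H^{n-1}/D)^{1/2}|g_0x|,
\end{equation}
\begin{equation}\label{eq:g0wedge}
|x\wedge x'|\ll (H^{n-2}/D)^{1/2}|g_0x\wedge g_0x'|.
\end{equation}
If $Q$ is definite, every zero of $F$ satisfies $|g_0(x+\xi)|^2=2|N|$, and so
\begin{equation}\label{eq:definite}
|x|\ll H^n/D.
\end{equation}

To a frame $g$ we attach the lattice $\Lambda=g\Z^n$ of covolume $D^{1/2}$. It is even for the bilinear form $z^{T}Jz'$, and its dual for this form is $\Lambda^*=gA^{-1}\Z^n\supset\Lambda$. Let $\mu_1\leq\dots\leq\mu_n$ be the successive minima of $\Lambda$ in the Euclidean norm, and put
\begin{equation*}
\nu:=\prod_{i=1}^{n}\max(1,\mu_i^{-1}).
\end{equation*}

\begin{lem}\label{lem:minima}
We have $\mu_{n-1}\geq1$ and $\mu_1\mu_n\geq1$. If $Q$ is anisotropic, then $\mu_1\geq1$.
\end{lem}
\begin{proof}
For $z,z'\in\Lambda$ the number $z^{T}Jz'$ is an integer of absolute value at most $|z||z'|$. So the vectors of length less than $1$ span a totally isotropic subspace. Its dimension is at most $\lfloor n/2\rfloor=n-2$, and is zero if $Q$ is anisotropic. A shortest vector cannot be orthogonal to $n$ independent vectors, which gives $\mu_1\mu_n\geq1$.
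\end{proof}

We use the following standard facts from the geometry of numbers \cite[Chapter VIII]{C2}. First, $\mu_1\cdots\mu_n\asymp D^{1/2}$. Second, $J\Lambda^*$ is the Euclidean dual of $\Lambda$, so the successive minima of $\Lambda^*$ satisfy $\mu_i^*\asymp1/\mu_{n+1-i}$. Third, a ball of radius $t$ contains $O(\prod_i\max(1,t/\mu_i))$ points of $\Lambda$. Consequently,
\begin{equation}\label{eq:gaussian}
\sum_{z\in z_0+\Lambda}\exp(-|z|^2/t^2)\ll\prod_{i=1}^{n}\max(1,t/\mu_i)
\end{equation}
uniformly in $z_0\in\R^n$, and similarly for $\Lambda^*$.

\subsection{Gauss sums}
Let $n=4$ and $e(t)=\exp(2\pi it)$. Define
\begin{equation*}
G(a,q):=\sum_{x\in(\Z/q\Z)^4}e\Big(\frac{aF(x)}{q}\Big),\qquad
S_q:=\sum_{\substack{a\bmod q\\ (a,q)=1}}G(a,q),\qquad
\mathfrak{S}:=\sum_{q=1}^{\infty}\frac{S_q}{q^4}.
\end{equation*}
We call $F$ \emph{reduced} if, for every prime $p$, it has a zero modulo $p$ at which the gradient does not vanish modulo $p$.

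\begin{lem}\label{lem:singular}
The series $\mathfrak S$ converges absolutely. If $F$ is reduced, then
\begin{equation*}
\mathfrak{S}\gg \big(D(1+|N|)\big)^{-\eps}.
\end{equation*}
\end{lem}
\begin{proof}
The function $S_q$ is multiplicative. Call $p$ bad if it divides the integer $4D^2N$. If $p$ is not bad and $q=p^j$, we diagonalize $Q$ modulo $q$ and obtain a product of four quadratic Gauss sums:
\begin{equation*}
G(a,q)=\Big(\frac{\det A}{q}\Big)q^2e\Big(-\frac{aN_q}{q}\Big),
\end{equation*}
where $N_q$ is an integer congruent to $N$ modulo $q$. Hence $|S_p|=p^2$, and $S_{p^j}=0$ for $j\geq2$. For all $q$, squaring and differencing give
\begin{equation*}
|G(a,q)|^2\leq q^4\,\#\{x\bmod q:\ Ax\equiv0\}\leq q^4D .
\end{equation*}
This proves absolute convergence. Moreover $\mathfrak S=\prod_p\sigma_p$, where
\begin{equation*}
\sigma_p=\lim_{j\to\infty}p^{-3j}\,\#\{x\bmod p^j:\ F(x)\equiv0\},
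\end{equation*}
and $\sigma_p\geq1-p^{-2}$ unless $p$ is bad.

By Hensel's lemma, $p^3\sigma_p$ is at least the number of non-singular zeros modulo $p$. Let $x_0$ be one of them, and write $F(x_0+y)\equiv\lambda(y)+Q(y)$, where $\lambda$ is a non-zero linear form over $\F_p$. If $Q$ is the zero polynomial modulo $p$, there are $p^3$ non-singular zeros. Otherwise the cubic $\lambda Q$ has at most $3p^3$ zeros in $\F_p^4$. On each line through the origin on which $\lambda Q$ does not vanish, $\lambda+Q$ has a simple root other than the origin. Thus $\sigma_p\geq\max(p^{-3},1-3/p)$ in all cases, and we multiply these bounds over the bad primes.
\end{proof}

\subsection{The Siegel theta function}\label{sec:theta}
Let $n=4$, let $Q$ be indefinite and fix a frame $g$. Replacing $F$ by $-F$ if necessary, we may assume that the signature is $(2+k,2-k)$, where $k=1$ if $\det A<0$ and $k=0$ if $\det A>0$. Put
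\begin{equation*}
(\theta_0,\kappa_0):=(\theta,\kappa),\qquad(\theta_1,\kappa_1):=(0,1),
\end{equation*}
so that $1/4-\theta_k^2=(2\kappa_k)^{-2}$.

Let $\ee_\gamma$, $\gamma\in\Lambda^*/\Lambda$, be the standard orthonormal basis of $\C[\Lambda^*/\Lambda]$. For $\tau=u+iv$ in the upper half-plane $\HH$ define
\begin{equation*}
\Theta(\tau):=v\sum_{\gamma\in\Lambda^*/\Lambda}\ee_\gamma\sum_{z\in\gamma}e\big(\tfrac12u\,z^{T}Jz\big)\exp(-\pi v|z|^2).
\end{equation*}
Let $\Gamma=\SL_2(\Z)$. For $\delta\in\Gamma$ with bottom row $(q,d)$ write $j_\delta(\tau)=(q\tau+d)/|q\tau+d|$. By \cite[Theorem 4.1]{B}, the function $f=\Theta$ satisfies
\begin{equation}\label{eq:automorphy}
f(\delta\tau)=j_\delta(\tau)^k\rho(\delta)f(\tau),\qquad\delta\in\Gamma,
\end{equation}
where $\rho$ is the Weil representation of $\Lambda^*/\Lambda$. Since the rank is even, $\rho$ is a unitary representation of $\Gamma$, trivial on a principal congruence subgroup. The translation $\tau\mapsto\tau+1$ multiplies $\ee_\gamma$ by $e(\frac12z^{T}Jz)$, $z\in\gamma$.

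Let $\Hil$ be the Hilbert space of functions satisfying \eqref{eq:automorphy} which are square-integrable on $\Gamma\backslash\HH$ for the measure $v^{-2}du\,dv$. The Laplacian of weight $k$,
\begin{equation*}
\Delta:=v^2(\partial_u^2+\partial_v^2)-ikv\,\partial_u,
\end{equation*}
is self-adjoint on $\Hil$. Let $\Hil_0$ be the orthogonal complement of the constant functions in $\Hil$. Then
\begin{equation}\label{eq:gap}
-\Delta\geq\tfrac14-\theta_k^2\quad\text{on }\Hil_0.
\end{equation}
For $k=1$ this holds because $-\Delta-1/4$ is the product of the Maass lowering operator and its adjoint. For $k=0$ the components of $f\in\Hil$ are functions on a congruence surface, and \eqref{eq:gap} is the theorem of Kim and Sarnak \cite{KS}.

\subsection{Poincar\'e series}
Let $\gamma_0$ be the coset $g\xi+\Lambda$. For $z=g(x+\xi)\in\gamma_0$ we have $\frac12z^{T}Jz=F(x)+N$. So if $f$ satisfies \eqref{eq:automorphy}, the function $f_{\gamma_0}(\tau)e(-Nu)$ has period $1$ in $u$. We set
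\begin{equation*}
c_f(v):=\int_0^1f_{\gamma_0}(u+iv)e(-Nu)\,du .
\end{equation*}
In particular,
\begin{equation}\label{eq:count}
c_\Theta(v)=v\sum_{\substack{x\in\Z^4\\F(x)=0}}\exp\big(-\pi v|g(x+\xi)|^2\big).
\end{equation}
If $f$ is constant, then $c_f=0$. Indeed, either $f_{\gamma_0}=0$ or $N$ is a non-zero integer.

For real $\psi\in C_c^\infty(\R)$ let $\phi_\psi(\tau)=v^{1/2}\psi(-\log v)e(Nu)\ee_{\gamma_0}$, and define
\begin{equation*}
P_\psi(\tau):=\frac12\sum_{\delta\in\Gamma_u\backslash\Gamma}j_\delta(\tau)^{-k}\rho(\delta)^{-1}\phi_\psi(\delta\tau),
\end{equation*}
where $\Gamma_u$ is the group of upper triangular unipotent matrices in $\Gamma$. This function is smooth and compactly supported modulo $\Gamma$. For any locally integrable $f$ satisfying \eqref{eq:automorphy}, unfolding gives
\begin{equation}\label{eq:unfold}
\langle f,P_\psi\rangle=\int_{\R}c_f(e^{-r})e^{r/2}\psi(r)\,dr .
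\end{equation}
Hence $P_\psi\in\Hil_0$. Applying $\Delta$ to $\phi_\psi$, we find that
\begin{equation}\label{eq:intertwine}
(\Delta+\tfrac14)P_\psi=P_{\mathcal L\psi},\qquad\mathcal L\psi:=\psi''-V\psi,
\end{equation}
where
\begin{equation*}
V(r):=(2\pi Ne^{-r})^2-2\pi kNe^{-r}\geq-\tfrac14 .
\end{equation*}

Fix a smooth function $\psi_0\geq0$ with support in $[0,1]$ and integral $1$, and put $\psi_R(r)=\psi_0(r-R)$ for $R\geq0$. Uniformly in $\tau$, there are $O(e^{R})$ cosets $\delta$ with $\Im\delta\tau\geq e^{-R-1}$, see \cite[Lemma 2.10]{I}. Each contributes $O(e^{-R/2})$ to $P_{\psi_R}(\tau)$. Therefore
\begin{equation}\label{eq:Pnorm}
\|P_{\psi_R}\|\ll e^{R/2}.
\end{equation}

\section{Reduction of the equation}\label{sec:reduction}

Here we pass from a soluble quaternary equation to a reduced one, keeping track of the shape of the new lattice.

\begin{lem}\label{lem:reduction}
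Let $n=4$ and let $x_0$ be an integer zero of $F$. There are a non-singular integer matrix $M$ and positive integers $m$, $\ell$, $s$ such that
\begin{equation*}
F'(y):=F(x_0+My)/m
\end{equation*}
has integer coefficients and is reduced. Its invariants $D'$ and $N'=N/m$ satisfy
\begin{equation}\label{eq:red1}
D'\mid D,\qquad s^2\mid D',\qquad s\mid 2D'N',
\end{equation}
and
\begin{equation}\label{eq:red2}
\ell\Z^4\subset M\Z^4,\qquad \ell\mid m,\qquad \ell^2/m\leq sD/D'.
\end{equation}
If $Q$ is isotropic, then in addition $m\leq D/\sqrt{D'}$.
\end{lem}
\begin{proof}
We start with the polynomial $F(x_0+y)$ on $\Z^4$ and repeat the following step. Suppose that we have an integral polynomial on a lattice $L$, vanishing at the origin, with quadratic part $Q_L$. Suppose that all its zeros modulo a prime $p$ are singular. Then its linear part is divisible by $p$, and the zeros of $Q_L$ in $L/pL$ lie in the radical of the associated bilinear form. They therefore form a subspace, of codimension $r$ say. On the quotient $Q_L$ is anisotropic over $\F_p$, so $r\leq2$. We pass to the sublattice
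\begin{equation*}
L_1=\{y\in L:\ p\mid Q_L(y)\}\supset pL
\end{equation*}
of index $p^r$ and divide the polynomial by $p$. The result is integral on $L_1$. We call this a step of type $r$.

Such a step multiplies $D$ by $p^{2r-4}$. It multiplies the positive integer $2D|N|$ by $p^{2r-5}<1$, so the process ends, and it ends with a reduced polynomial. Steps at $p$ are invertible modulo other primes, so we can treat the primes one after another. We make two observations about steps of type $2$.

First, after such a step the two-dimensional space $pL/pL_1$ lies in the radical of the new bilinear form modulo $p$. Let $s$ be the product of the primes at which the last step has type $2$. The matrix $A'$ of $F'$ has rank at most $2$ modulo each $p\mid s$. Hence $p^2\mid D'$ and $\adj(A')\equiv0\pmod p$. In view of \eqref{eq:DN}, this proves \eqref{eq:red1}.

Second, suppose that two consecutive steps $L\supset L_1\supset L_2$ at $p$ have type $2$. The form $Q_L/p$ is divisible by $p$ on $pL$, so $pL\subset L_2$. Comparing indices gives $L_2=pL$. This cannot happen if $Q$ is isotropic, since a primitive isotropic vector of $L$ would lie in $L_2$.

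Fix $p$. Let $a_0$ and $a_1$ be the numbers of steps of types $0$ and $1$. Group the steps of type $2$ into maximal runs, of lengths $j_1,\dots,j_t$. Each run is either final or followed by a step of another type, so $t\leq a_0+a_1+v_p(s)$. We have
\begin{equation*}
v_p(m)=a_0+a_1+\sum_i j_i,\qquad v_p(D/D')=4a_0+2a_1 .
\end{equation*}
Define $\ell$ by $v_p(\ell)=a_1+\sum_i\lceil j_i/2\rceil$. Then $\ell\mid m$, and $\ell\Z^4\subset M\Z^4$ by the second observation. Furthermore,
\begin{equation*}
v_p(\ell^2/m)\leq a_1-a_0+t\leq 2a_1+v_p(s)\leq v_p(sD/D'),
\end{equation*}
which gives \eqref{eq:red2}. If $Q$ is isotropic, all $j_i$ equal $1$. Then $v_p(m)\leq2a_0+2a_1+v_p(s)$, and so $m\leq sD/D'\leq D/\sqrt{D'}$.
\end{proof}

\section{Contribution of the square-integrable part}\label{sec:L2}

In Sections \ref{sec:L2}--\ref{sec:wave} we keep the assumptions of Section \ref{sec:theta}. The function $\Theta$ is not square-integrable, because of the term $v\ee_0$. This term is annihilated by $\Delta$.

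\begin{lem}\label{lem:norm}
We have $\Delta\Theta\in\Hil$ and
\begin{equation*}
\|\Delta\Theta\|\ll(\mu_4+\nu D^{1/4})\log(2+\mu_4).
\end{equation*}
\end{lem}
\begin{proof}
The operator $\Delta$ multiplies the term of $\Theta$ indexed by $z$ by
\begin{equation*}
\pi^2v^2|z|^4-2\pi v|z|^2-\pi^2v^2(z^{T}Jz)^2+\pi kv\,z^{T}Jz .
\end{equation*}
Hence the $\gamma$-component of $\Delta\Theta$ is $O(v\sum_{0\neq z\in\gamma}e^{-v|z|^2})$. Summing the squares over $\gamma$ and integrating over the standard fundamental domain, we get
\begin{equation*}
\|\Delta\Theta\|^2\ll\int_{1/4}^{\infty}\Big(\max_\gamma\sum_{z\in\gamma}e^{-v|z|^2}\Big)\Big(\sum_{0\neq z\in\Lambda^*}e^{-v|z|^2}\Big)dv .
\end{equation*}
Put $t=v^{-1/2}\leq2$, and recall that $\mu_1^*\asymp1/\mu_4$ and $\mu_1^*\leq\mu_1$.

Suppose that $t<\mu_1^*$. By \eqref{eq:gaussian} the first factor is $O(1)$ and the second is $O(\exp(-\frac12v(\mu_1^*)^2))$. This range contributes $O(\mu_4^2)$.

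Now suppose that $\mu_1^*\leq t\leq2$. The first factor is $O(1+t\nu)$. If $t<\mu_2^*$, the second is $O(t\mu_4)$. If $t\geq\mu_2^*$, it is
\begin{equation*}
\ll t^2\prod_i\max(1,1/\mu_i^*)\asymp t^2\prod_i\max(1,\mu_i)\asymp t^2\nu D^{1/2}.
\end{equation*}
So this range, if it is not empty, contributes
\begin{multline*}
\ll\int_{\mu_1^*}^{2}(1+t\nu)(t\mu_4+t^2\nu D^{1/2})\frac{dt}{t^3}\\
\ll\mu_4^2+(\nu\mu_4+\nu^2D^{1/2})\log(2+\mu_4).
\end{multline*}
Since $\nu\mu_4\leq\mu_4^2+\nu^2$, this is acceptable.
\end{proof}

By \eqref{eq:gap}, the operator $\Delta$ has a bounded inverse on $\Hil_0$. Applying this inverse to the projection of $\Delta\Theta$ onto $\Hil_0$, we obtain a function $\mathcal R\in\Hil_0$, which is smooth by elliptic regularity. Thus
\begin{equation}\label{eq:decomposition}
\Theta=\mathcal E+\mathcal R,\qquad\|\mathcal R\|\ll(\mu_4+\nu D^{1/4})\log(2+\mu_4),
\end{equation}
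where $\Delta\mathcal E$ is a constant function. We refer to $\mathcal E$ as the harmonic part.

\section{Contribution of the harmonic part}\label{sec:harmonic}

The coefficient $c_{\mathcal E}$ can be computed exactly. Let $W$ be the Whittaker function $W_{\lambda,1/2}$ with $\lambda=\frac k2\sgn N$. It is real and continuous on $[0,\infty)$, and its value at $0$ is positive for each of $\lambda=0,\pm\frac12$.

\begin{lem}\label{lem:harmonic}
With $\mathfrak J_0=\pi$ and $\mathfrak J_1=2$, we have
\begin{equation*}
c_{\mathcal E}(v)=\frac{\mathfrak J_k\mathfrak S}{D^{1/2}}\,\frac{W(4\pi|N|v)}{W(0)}.
\end{equation*}
\end{lem}
\begin{proof}
In this proof $F$ and $g$ are fixed, and no uniformity is needed. Since $c_{\Delta\mathcal E}=0$, we have
\begin{equation}\label{eq:ode}
v^2c_{\mathcal E}''+(2\pi kNv-4\pi^2N^2v^2)c_{\mathcal E}=0 .
\end{equation}
This is Whittaker's equation in the variable $4\pi|N|v$. The function $c_\Theta$ decays as $v\to\infty$, and $\int_1^\infty|c_{\mathcal R}|^2v^{-2}dv$ is finite. So $c_{\mathcal E}$ does not grow exponentially, and
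\begin{equation*}
c_{\mathcal E}(v)=\alpha\,W(4\pi|N|v)/W(0)
\end{equation*}
for some constant $\alpha$.

To find $\alpha$, we compare $\mathcal E$ with an incomplete Eisenstein series. Let $\chi$ be a smooth function equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Put
\begin{equation*}
E(\tau):=\sum_{\delta\in\pm\Gamma_u\backslash\Gamma}\chi(\Im\delta\tau)\,\Im(\delta\tau)\,j_\delta(\tau)^{-k}\rho(\delta)^{-1}\ee_0 .
\end{equation*}
The sum is well defined, because letting $v\to\infty$ in \eqref{eq:automorphy} shows that $\rho(-I)\ee_0=(-1)^k\ee_0$. For $v\geq2$ we have $E(\tau)=v\ee_0$. Hence $\Theta-E\in\Hil$, and so $\mathcal E-E\in\Hil$.

Let $\delta$ have bottom row $(q,-a)$ with $q\geq1$, take $\tau=a/q+iv$, and let $v\to0$. Splitting the sum over $x$ into classes modulo $q$ gives
\begin{equation*}
v\,\Theta_{\gamma_0}(\tau)\to q^{-4}D^{-1/2}e(aN/q)G(a,q).
\end{equation*}
On the other hand $j_\delta(\tau)=i$ and $v\,\Theta(\delta\tau)\to q^{-2}\ee_0$. By \eqref{eq:automorphy},
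\begin{equation*}
i^{-k}\big(\rho(\delta)^{-1}\ee_0\big)_{\gamma_0}=q^{-2}D^{-1/2}e(aN/q)G(a,q).
\end{equation*}
We insert this into the definition of $c_E(v)$, unfold the sum over $a$, and substitute $u=a/q+tv$. For $v<1$ the result is
\begin{equation*}
c_E(v)=\frac{1}{D^{1/2}}\sum_{q=1}^{\infty}\frac{S_q}{q^4}\int_{\R}\frac{(1+it)^ke(-Ntv)}{(1+t^2)^{1+k/2}}\,\chi\Big(\frac{1}{q^2v(1+t^2)}\Big)dt .
\end{equation*}
By Lemma \ref{lem:singular} and dominated convergence, $c_E(v)\to\mathfrak J_k\mathfrak SD^{-1/2}$ as $v\to0$. It follows from \eqref{eq:unfold} that
\begin{equation}\label{eq:limit}
\lim_{R\to\infty}e^{-R/2}\langle\mathcal E-E,P_{\psi_R}\rangle=\big(\alpha-\mathfrak J_k\mathfrak SD^{-1/2}\big)\int_{\R} e^{r/2}\psi_0(r)\,dr .
\end{equation}

It remains to show that $e^{-R/2}P_{\psi_R}$ tends weakly to $0$ in $\Hil$. By \eqref{eq:unfold} and \eqref{eq:Pnorm}, it is enough to prove that $c_f(v)\to0$ as $v\to0$ when $f\in\Hil$ is continuous and compactly supported modulo $\Gamma$. Choose an integer $l\geq3$ such that $\rho$ is trivial on $\Gamma(l)$ and $lN\in\Z$. Then $f_{\gamma_0}$ lifts to a continuous compactly supported function on $\Gamma(l)\backslash\SL_2(\R)$. The number $c_f(v)$ is its average against $e(-Nu)$ over the horocycle $0\leq u\leq l$ at height $v$. By mixing, every fixed arc of this horocycle becomes equidistributed as $v\to0$, see \cite[Section 7]{EM}. Since $\int_0^le(-Nu)\,du=0$, the claim follows. So the limit \eqref{eq:limit} is zero.
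\end{proof}

\section{The wave equation}\label{sec:wave}

We now construct a test function which magnifies the harmonic part and does not magnify $\mathcal R$. Let $U_T(r)$ be the solution of
\begin{equation*}
\partial_T^2U_T=(\mathcal L-\theta_k^2)U_T,\qquad U_0=\psi_R,\qquad\partial_TU_T\big|_{T=0}=0 .
\end{equation*}
This is a one-dimensional wave equation with a smooth potential. Its solution is smooth and real, and for $T\geq0$ it is supported in $[R-T,R+T+1]$. Since $\mathcal L\leq1/4$ on $L^2(\R)$, we have $\|U_T\|_2\leq\cosh(T/2)\|\psi_0\|_2$. In particular,
\begin{equation}\label{eq:U1}
\int_{\R}|U_T(r)|\,dr\ll e^{T}.
\end{equation}

\begin{lem}\label{lem:wave}
For $R,T\geq0$ we have $\|P_{U_T}\|\ll e^{R/2}$ and
\begin{equation*}
\langle\mathcal E,P_{U_T}\rangle=\cosh\Big(\frac{T}{2\kappa_k}\Big)\langle\mathcal E,P_{\psi_R}\rangle .
\end{equation*}
\end{lem}
\begin{proof}
By \eqref{eq:intertwine}, the function $P(T)=P_{U_T}\in\Hil_0$ satisfies
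\begin{equation*}
P''=-\big(\theta_k^2-\tfrac14-\Delta\big)P,\qquad P'(0)=0 .
\end{equation*}
The operator in parentheses is non-negative on $\Hil_0$ by \eqref{eq:gap}. Hence
\begin{equation*}
P(T)=\cos\Big(T\sqrt{\theta_k^2-\tfrac14-\Delta}\,\Big)P_{\psi_R},
\end{equation*}
and the first claim follows from \eqref{eq:Pnorm}.

By \eqref{eq:ode}, the function $\beta(r)=e^{r/2}c_{\mathcal E}(e^{-r})$ satisfies $\mathcal L\beta=\beta/4$. Let $I(T)=\langle\mathcal E,P_{U_T}\rangle=\int\beta\,U_T$. Integration by parts gives $I''=(1/4-\theta_k^2)I$, and $I'(0)=0$. This proves the second claim.
\end{proof}

\begin{lem}\label{lem:key}
Let $F$ be a reduced polynomial in four variables with $Q$ indefinite, let $g$ be any frame, and put
\begin{equation*}
Z:=D^{1/2}\mu_4+D^{3/4}\nu .
\end{equation*}
Then $F$ has an integer zero $x$ with
\begin{equation*}
|g(x+\xi)|\ll(1+|N|)^{1/2+\eps}Z^{\kappa_k+\eps}.
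\end{equation*}
\end{lem}
\begin{proof}
Put $Y=2+|N|+Z$. Choose $R$ by $e^R=C(1+|N|)$, where $C$ is a large absolute constant. Then $W(4\pi|N|v)\geq W(0)/2$ for $v\leq e^{-R}$. By Lemmas \ref{lem:singular} and \ref{lem:harmonic},
\begin{equation*}
\langle\mathcal E,P_{\psi_R}\rangle\gg e^{R/2}D^{-1/2}Y^{-\eps}.
\end{equation*}
Therefore Lemma \ref{lem:wave} and \eqref{eq:decomposition} give
\begin{equation*}
\langle\mathcal E,P_{U_T}\rangle\gg e^{T/(2\kappa_k)}e^{R/2}D^{-1/2}Y^{-\eps},\qquad
\langle\mathcal R,P_{U_T}\rangle\ll Ze^{R/2}D^{-1/2}Y^{\eps}.
\end{equation*}
Choose $T$ by $e^{T/(2\kappa_k)}=C_\eps ZY^{2\eps}$ with $C_\eps$ large. Since $Z\geq D^{1/2}$, we obtain $|\langle\Theta,P_{U_T}\rangle|\geq1$.

By \eqref{eq:count}, \eqref{eq:unfold} and \eqref{eq:U1}, there is $v\in[e^{-R-T-1},e^{T}]$ such that
\begin{equation*}
v^{1/2}\sum_{F(x)=0}\exp\big(-\pi v|g(x+\xi)|^2\big)\gg e^{-T}.
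\end{equation*}
Let $\varrho$ be the least value of $|g(x+\xi)|$ over the integer zeros of $F$. By \eqref{eq:gaussian}, the left-hand side is $O(e^{-v\varrho^2}v^{1/2}\nu(1+v^{-2}))$. The quantities $v^{\pm1}$, $\nu$ and $e^T$ are all $\ll Y^{O(1)}$. Hence $v\varrho^2\ll\log Y$, and so $\varrho^2\ll e^{R+T}\log Y$, as required.
\end{proof}

\section{Automorphs of ternary equations}\label{sec:ternary}

In this section $n=3$ and $Q$ is indefinite. Consider the Clifford algebra of $Q$, in which $y^2=Q(y)$ and $yy'+y'y=y^{T}Ay'$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis of $\Z^3$. The ring
\begin{equation*}
\Ord=\Z+\Z\mathbf e_1\mathbf e_2+\Z\mathbf e_1\mathbf e_3+\Z\mathbf e_2\mathbf e_3
\end{equation*}
is an order of reduced discriminant $D/2$ in an indefinite quaternion algebra over $\Q$, see \cite[Chapter 22]{V}. Let $\Ord^1$ be its group of elements of reduced norm $1$.

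The elements of norm $1$ in $\Ord\otimes\R$ form a group isomorphic to $\SL_2(\R)$. It acts on $\R^3$ by conjugation and preserves $Q$. This action identifies the set of norms $y\mapsto|gy|$, where $g$ runs over the frames, with the hyperbolic plane $\HH$. We write $[g]\in\HH$ for the point attached to $g$, and $d$ for the hyperbolic distance. Then
\begin{equation}\label{eq:distortion}
|gy|\leq e^{d([g],[g'])}|g'y|,\qquad y\in\R^3 .
\end{equation}

\begin{lem}\label{lem:automorphs}
The group $\Ord^1$ preserves $\xi+\Z^3$. The area $\mathcal V$ of $\Ord^1\backslash\HH$ is $O(D^{1+\eps})$.
\end{lem}
\begin{proof}
If $y\in\xi+\Z^3$, then $Ay\in\Z^3$, and therefore
\begin{equation*}
\mathbf e_i\mathbf e_jy-y\mathbf e_i\mathbf e_j=(\mathbf e_j^{T}Ay)\mathbf e_i-(\mathbf e_i^{T}Ay)\mathbf e_j\in\Z^3 .
\end{equation*}
So for $\gamma\in\Ord^1$ the vector $\gamma y\gamma^{-1}-y=(\gamma y-y\gamma)\gamma^{-1}$ lies in the $\Z$-span of $\mathbf e_1$, $\mathbf e_2$, $\mathbf e_3$ and $\mathbf e_1\mathbf e_2\mathbf e_3$. Being a vector, it lies in $\Z^3$.

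Let $\mathcal M\supset\Ord$ be a maximal order, of reduced discriminant $d_0$. Then $[\mathcal M:\Ord]=D/(2d_0)$, and $\mathcal M^1\backslash\HH$ has area $\frac\pi3\prod_{p\mid d_0}(p-1)$, see \cite[Chapter 39]{V}. On each line $x+\F_p\cdot1$ in $\Ord/p\Ord$ the reduced norm is a monic quadratic polynomial. So the proportion of units in $\Ord_p$ is at least $\max(p^{-4},1-2/p)$. Consequently,
\begin{equation*}
[\mathcal M^1:\Ord^1]\leq\prod_{p\mid D}[\mathcal M_p^\times:\Ord_p^\times]\ll D^{\eps}[\mathcal M:\Ord],
\end{equation*}
which gives the bound for $\mathcal V$.
\end{proof}

We write $\mu_1(g)$ for the first minimum of $g\Z^3$.

\begin{lem}\label{lem:distance}
For any two frames $g$, $g'$ there is $\gamma\in\Ord^1$ with
\begin{equation*}
e^{d([g],\gamma[g'])}\ll D^{2\kappa+\eps}\Big(1+\frac1{\mu_1(g)}\Big)^{\kappa}\Big(1+\frac1{\mu_1(g')}\Big)^{\kappa}.
\end{equation*}
\end{lem}
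\begin{proof}
The frame $g$ identifies $\Ord\otimes\R$ with the even Clifford algebra of the fixed form $\frac12z^{T}Jz$. The elements $\gamma\in\Ord^1$ with $d([g],\gamma[g])\leq2$ lie in a fixed compact subset of this algebra. The quotient $\Ord/\Z$ becomes the lattice $\bigwedge^2\Lambda$, whose successive minima have the orders of magnitude $\mu_1\mu_2$, $\mu_1\mu_3$, $\mu_2\mu_3$. By Lemma \ref{lem:minima} there are $O(1+1/\mu_1(g))$ such elements $\gamma$. Hence the image $X$ in $\Ord^1\backslash\HH$ of the unit disc about $[g]$ has area
\begin{equation*}
|X|\gg(1+1/\mu_1(g))^{-1}.
\end{equation*}
Define $X'$ in the same way from $g'$.

We now argue as in \cite{FT}. Let $\Delta_0$ be the Laplacian on $\Ord^1\backslash\HH$. Since $\Ord^1$ is a congruence group, the Jacquet--Langlands correspondence \cite{JL} and \cite{KS} give $-\Delta_0\geq1/4-\theta^2$ on the complement of the constants. On this complement the operator
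\begin{equation*}
C_T=\cos\Big(T\sqrt{\theta^2-\tfrac14-\Delta_0}\,\Big)
\end{equation*}
has norm at most $1$, while it multiplies constants by $\cosh(T/(2\kappa))$. It solves a wave equation with propagation speed $1$. So if the distance between $X$ and $X'$ exceeds $T\geq0$, then
\begin{equation*}
0=\langle C_T\mathbf 1_X,\mathbf 1_{X'}\rangle\geq\cosh\Big(\frac{T}{2\kappa}\Big)\frac{|X||X'|}{\mathcal V}-\sqrt{|X||X'|}.
\end{equation*}
Thus $e^T\ll(\mathcal V^2/(|X||X'|))^{\kappa}$, and we apply Lemma \ref{lem:automorphs}.
\end{proof}

\section{Proof of main theorems}\label{sec:main}

In view of \eqref{eq:definite}, we may assume in Theorems \ref{thm:main1} and \ref{thm:main2} that $Q$ is indefinite. By \eqref{eq:sizes} it suffices to bound $|x+\xi|$.

\subsection{Proof of Theorem \ref{thm:main1}}
Take $F'$, $M$, $m$, $\ell$, $s$ from Lemma \ref{lem:reduction}. The matrix $g'=m^{-1/2}g_0M$ is a frame for $F'$. Let $\mu_i$, $\nu$, $Z$ refer to $F'$ and $g'$, and put
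\begin{equation*}
K:=mH^3/D .
\end{equation*}
If $x=x_0+My$, then $x+\xi=M(y+\xi')$, and \eqref{eq:g0} gives $|x+\xi|\ll K^{1/2}|g'(y+\xi')|$. The estimates below show that $Z\ll H^{O(1)}$. Hence Lemma \ref{lem:key} yields an integer zero of $F$ with
\begin{equation}\label{eq:final}
|x+\xi|\ll H^{\eps}\big(K+K|N'|\big)^{1/2}Z^{\kappa_k}.
\end{equation}
By \eqref{eq:sizes}, \eqref{eq:g0} and \eqref{eq:red2},
\begin{equation}\label{eq:Kmu}
K|N'|\ll H^8/D^2,\qquad\mu_4^2\ll H\ell^2/m\leq H\min(sD/D',m).
\end{equation}

\subsubsection*{Anisotropic case}
Here $\nu=1$ by Lemma \ref{lem:minima}, so
\begin{equation*}
Z\ll(HsD)^{1/2}+D^{3/4}.
\end{equation*}
By \eqref{eq:red1} we have $s\leq2D|N'|$ and $s\leq D^{1/2}$. Therefore $K+K|N'|\ll H^8/(sD)$. Since $D\ll H^4$ and $sD\ll H^6$, the bound \eqref{eq:final} becomes
\begin{align*}
|x+\xi|&\ll H^{4+\eps}\big(H^{\kappa_k/2}(sD)^{(\kappa_k-1)/2}+D^{3\kappa_k/4-1/2}\big)\\
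&\ll H^{1+7\kappa_k/2+\eps}+H^{2+3\kappa_k+\eps}\ll H^{2+3\kappa_k+\eps}.
\end{align*}
As $\mu_1\geq1$, we also have $\mu_4\ll D^{1/2}$ and $Z\ll D$. Inserting this into \eqref{eq:final} gives $|x+\xi|\ll H^{4+\eps}D^{\kappa-1/2}$.

\subsubsection*{Isotropic case}
Here $m\leq D/\sqrt{D'}$, so $K\leq H^3/\sqrt{D'}$. By Lemma \ref{lem:minima},
\begin{equation*}
\nu\leq\max\big(1,\ \mu_1^{-1},\ (\mu_1\mu_2)^{-1}\big).
\end{equation*}
From \eqref{eq:g0wedge} we obtain
\begin{equation*}
(\mu_1\mu_2)^{-1}\ll mH/\sqrt D\leq H\sqrt{D/D'}.
\end{equation*}
Next, $\mu_1^{-1}\ll K^{1/2}$ by \eqref{eq:g0}, and $\mu_1^{-1}\leq\mu_4\ll(Hm)^{1/2}$ by Lemma \ref{lem:minima} and \eqref{eq:Kmu}. Multiplying these two bounds gives
\begin{equation*}
\mu_1^{-2}\ll mH^2/\sqrt D\leq H^2\sqrt{D/D'}.
\end{equation*}
Hence $\nu\ll H\sqrt{D/D'}$, and
\begin{equation*}
Z\ll(D'Hm)^{1/2}+(D')^{3/4}\nu\ll HD^{1/2}(D')^{1/4}.
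\end{equation*}
Since $D'\leq D\ll H^4$ and $1\leq\kappa_k\leq4/3$, it follows from \eqref{eq:final} that
\begin{align*}
|x+\xi|&\ll H^{3/2+\kappa_k+\eps}D^{\kappa_k/2}(D')^{(\kappa_k-1)/4}+H^{4+\kappa_k+\eps}D^{3\kappa_k/4-1}\\
&\ll H^{1/2+4\kappa_k+\eps}+H^{4+\kappa_k+\eps}\ll H^{2+3\kappa_k+\eps}.
\end{align*}
The theorem follows, because $\kappa_k=1$ if $\det A<0$ and $\kappa_k=\kappa$ if $\det A>0$. \qed

\subsection{Proof of Theorem \ref{thm:main2}}
Let $x_0$ be an integer zero and $y_0=x_0+\xi$, so that $Q(y_0)=N\neq0$. Completing $y_0$ to a real orthogonal basis for $Q$, we find a frame $g_1$ with $|g_1y_0|^2=2|N|$. We claim that it can be chosen with
\begin{equation}\label{eq:thick}
1/\mu_1(g_1)\ll1+|N|^{1/2}.
\end{equation}
A primitive vector $w\in\Z^3$ with $|g_1w|<1$ is isotropic. If the integer $w^{T}Ay_0$ is not zero, then $|g_1w||g_1y_0|\geq1$, in agreement with \eqref{eq:thick}. Suppose that the plane orthogonal to $y_0$ is isotropic. Then it contains exactly two pairs $\pm w$, $\pm w'$ of primitive isotropic vectors, and $|g_1w||g_1w'|\geq|w^{T}Aw'|\geq1$. For $t>0$, the map fixing $y_0$ and sending $w,w'$ to $tw,t^{-1}w'$ preserves $Q$. Composing $g_1$ with it, we can arrange that $|g_1w|=1$, and hence that $|g_1w'|\geq1$. This proves the claim.

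Apply Lemma \ref{lem:distance} to $g_0$ and $g_1$, and let $\gamma$ be the resulting element. By Lemma \ref{lem:automorphs}, $x=\gamma y_0\gamma^{-1}-\xi$ is an integer zero of $F$. The norm attached to $\gamma[g_1]$ takes the value $(2|N|)^{1/2}$ at $x+\xi$. So \eqref{eq:sizes}, \eqref{eq:g0} and \eqref{eq:distortion} give
\begin{equation*}
|x+\xi|\ll H^3D^{2\kappa-1+\eps}\Big(1+\frac1{\mu_1(g_0)}\Big)^{\kappa}\Big(1+\frac1{\mu_1(g_1)}\Big)^{\kappa}.
\end{equation*}
If $Q$ is anisotropic, the last two factors are bounded. In general, $1/\mu_1(g_0)\ll H/\sqrt D$ by \eqref{eq:g0}, and $1+1/\mu_1(g_1)\ll H^2/\sqrt D$ by \eqref{eq:thick} and \eqref{eq:sizes}. Using $D\ll H^3$, we conclude that
\begin{equation*}
|x+\xi|\ll H^{3+2\kappa+\eps}D^{3\kappa/2-1}+H^{3+3\kappa+\eps}D^{\kappa-1}\ll H^{13\kappa/2+\eps}.
\end{equation*}
\qed

\subsection{Proof of Theorem \ref{thm:main3}}
We combine the chain of linear forms in Kneser's example \cite{C1} with a quadratic form which is anisotropic over $\Q_2$. Take $(a,\eta)=(1,1)$ for a definite example and $(a,\eta)=(7,-1)$ for an indefinite one. Let $X$ be a large power of $2$, and put $P=X^{n+1}$ and $N=(a+\eta)P^2$. Define
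\begin{equation*}
F(x)=ay_1^2+\eta(y_2^2+\dots+y_n^2)-N,
\end{equation*}
where
\begin{equation*}
y_1=x_1+h_1,\qquad y_2=x_2-\eta Xx_1+h_2,\qquad y_i=x_i-Xx_{i-1}+h_i\quad(i\geq3).
\end{equation*}
The integers $h_i$ will be chosen so that $F$ has height $\asymp X^2$. The map $x\mapsto y$ is a bijection of $\Z^n$, and $y=(P,P,0,\dots,0)$ gives an integer zero. Also $D=2^na$.

Let $w_i=\sum_{j=0}^{n-i}X^{-2j}$ for $2\leq i\leq n$, and $w_1=a+\eta a^2X^{-2}w_2$. Starting from $N_1=N$, define successively
\begin{equation*}
h_i=\big\lfloor\sqrt{N_i/w_i}\big\rfloor,\qquad N_2=\eta(N_1-ah_1^2),\qquad N_{i+1}=N_i-h_i^2\quad(2\leq i\leq n).
\end{equation*}
Then $N_i=w_ih_i^2+O(h_i)$. It follows that $h_1\asymp X^{n+1}$ and
\begin{equation*}
N_2=w_2(ah_1/X)^2+O(h_1),\qquad N_{i+1}=w_{i+1}(h_i/X)^2+O(h_i)\quad(2\leq i<n).
\end{equation*}
By induction, $N_i>0$ and $h_i\asymp X^{n+2-i}$ for $i\leq n$, with
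\begin{equation*}
h_2=ah_1/X+O(X),\qquad h_{i+1}=h_i/X+O(X)\quad(2\leq i<n).
\end{equation*}
Finally, $N_{n+1}\ll h_n\ll X^2$. The linear coefficients of $F$ are
\begin{equation*}
2(ah_1-Xh_2),\qquad2\eta(h_i-Xh_{i+1})\quad(2\leq i<n),\qquad2\eta h_n,
\end{equation*}
and the constant term is $-\eta N_{n+1}$. All of them are $O(X^2)$, so $H\asymp X^2$.

Now let $x$ be any integer zero. We have $a\equiv\eta\pmod 8$, and a sum of at most four squares is divisible by $8$ only if all its terms are even. This shows that $Q$ is anisotropic. Since $a+\eta$ is even, it also shows, by repeated division by $4$, that $P$ divides every $y_i$. On the other hand, $h_1/P$ tends to $\sqrt2$ or to $\sqrt{6/7}$ as $X\to\infty$, and neither limit is an integer. Hence
\begin{equation*}
|y_1-h_1|\gg P+|y_1|,
\end{equation*}
while the equation gives $y_i-h_i\ll P+|y_1|$ for $i\geq2$. In the identity
\begin{equation*}
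x_n=\eta X^{n-1}(y_1-h_1)+\sum_{i=2}^{n}X^{n-i}(y_i-h_i)
\end{equation*}
the first term therefore dominates. Thus $|x_n|\gg X^{n-1}P=X^{2n}\asymp H^n$. \qed

\end{document}
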